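\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{ques}[theo]{Question}
\def\defin#1{\textbf{\emph{#1}}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\FF{\mathbf{F}}
\newcommand\cost{\mathcal{C}}
\newcommand\ccost{c\mathcal{C}}
\newcommand\ul{\mathfrak{u}}
\newcommand\eps{\varepsilon}
\newcommand\ii{\mathrm{i}}
\newcommand\PSL{\mathrm{PSL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\rank{\mathrm{rank}}
\newcommand\fas{\mathrm{fas}}
\newcommand\as{\mathrm{as}}
\newcommand\St{\mathrm{St}}

\begin{document}
\title{Non-standard limits of actions and the discontinuity of cost}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Carderi, Gaboriau and de la Salle proved that the cost of an ultraproduct of actions of a finitely generated group is at least the limit of the costs, and asked whether the inequality can be strict. We show that it can for every lattice of $\PSL_2(\C)$, with free ergodic actions of cost $1$. In the Picard group we construct a locally-globally convergent Farber sequence whose normalized ranks accumulate at every value that their theorem allows. A finite index subgroup has a sequence of normal subgroups with rank gradient $0$ and combinatorial cost larger than $1$.
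\end{abstract}

\tableofcontents

\section{Introduction}

The cost of a probability measure preserving (p.m.p.)\ action counts generators, however long it takes to recover the action from them. A limit of actions only remembers what can be done in a bounded number of steps. This paper is about the resulting gap.

Let $(a_n)_n$ be p.m.p.\ actions of a finitely generated group $\Gamma$, and let $a_\ul$ be their ultraproduct along a non principal ultrafilter $\ul$. Write $\cost$ for the groupoid cost, $\ccost_\ul$ for the $\ul$-version of Elek's combinatorial cost \cite{Elek}, and $\mathscr C_*(\Gamma)$ for the infimum of the costs of $\Gamma$-actions. The main theorem of Carderi, Gaboriau and de la Salle \cite[Theorem 1.1]{CGS} reads
\begin{equation}\label{eq:CGS}
\cost(a_\ul)=\ccost_\ul((a_n)_n)\ \geq\ \lim_\ul\cost(a_n)\ \geq\ \mathscr C_*(\Gamma).
\end{equation}
Ab\'ert and T\'oth \cite[Theorem 1, Proposition 16]{AT} independently obtained a version for local-global limits. The first inequality is an equality for nested sequences, and also when $\Gamma$ has fixed price and $a_\ul$ is free. Whether it can be strict is \cite[Question 4.3]{CGS}. Our first result answers this, for instance for the fundamental group of any closed orientable hyperbolic $3$-manifold.

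\begin{theo}[Section~\ref{sec:lattices}]\label{th:lattices}
Every lattice $\Gamma<\PSL_2(\C)$ has a sequence $(a_n)_n$ of free ergodic p.m.p.\ actions such that
\[\cost(a_n)=1\ \text{ for all }n,\qquad \inf_\ul\cost(a_\ul)>1 .\]
\end{theo}

Thus cost is not continuous on the compact space \cite{AE} of weak equivalence classes, even among free ergodic actions.

We turn to finite actions. A sequence $(\Gamma_n)_n$ of finite index subgroups is \defin{Farber} if all ultraproducts of the actions on $\Gamma/\Gamma_n$ are free. Its \defin{rank gradient} is $\lim_n(\rank(\Gamma_n)-1)/[\Gamma:\Gamma_n]$, when this limit exists. Our main result shows that, even for Farber sequences with a prescribed limit, there may be no constraint beyond \eqref{eq:CGS}.

\begin{theo}[Section~\ref{sec:farber}]\label{th:range}
The Picard group $\Gamma=\PSL_2(\Z[\ii])$ has a free profinite action $a$ with $\cost(a)>1$, and a Farber sequence $(\Gamma_n)_n$ converging locally-globally to $a$, such that the set of limit points of
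\[1+\frac{\rank(\Gamma_n)-1}{[\Gamma:\Gamma_n]}\]
is the whole interval $[1,\cost(a)]=[\mathscr C_*(\Gamma),\cost(a)]$.
\end{theo}

Every subsequence has combinatorial cost $\cost(a)$. So local-global convergence does not force the rank gradient to exist, and the limit action does not determine the rank gradient when it exists. Normality does not restore equality in \eqref{eq:CGS} either.

\begin{theo}[Section~\ref{sec:normal}]\label{th:normal}
Some torsion free finite index subgroup of $\PSL_2(\Z[\ii])$ has a Farber sequence of normal subgroups with rank gradient $0$ and with $\inf_\ul\cost(a_\ul)>1$.
\end{theo}

All three theorems come from a dictionary between cost and orderings of digraphs. For a finite digraph $V$, let $\fas_q(V)$ be the minimum, over all $f\colon V\to\{1,\dots,q\}$, of the proportion of arcs $u\to v$ with $f(u)\geq f(v)$. Then $\fas(V)=\min_q\fas_q(V)$ is the density of a smallest \defin{feedback arc set}. To regular digraphs $V$ we attach actions of the reflection group of the ideal octahedron. Their cost minus one is comparable to $\fas(V)$, up to a small error, while their Lipschitz costs minus one are bounded below by a multiple of $\fas_q(V)$ with $q$ bounded (Section~\ref{sec:circuits}). It remains to find digraphs for which $\fas$ is small and $\fas_q$ is not (Section~\ref{sec:digraphs}).

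\medskip
A strict inequality with $a_\ul$ free requires a group without fixed price. Such a group is constructed in the recent preprint \cite{OAI}, which is the closest earlier work. It compares a Bernoulli shift with its extensions by cyclic height functions. This does not settle the question, since the inequality is an equality along nested sequences of such extensions. We use no result of \cite{OAI}, but we share with it two ideas: propagating generators along an order, and passing to random finite models.

Our lower bound is homological. It combines Stallings folds \cite{Sta}, Jaikin-Zapirain's $L^2$-closures \cite{JZ}, a curvature count in the spirit of Wise \cite{Wise}, and the L\"uck approximation lemma of \cite{CGS}. Almost acyclic digraphs whose cuts are all nearly balanced are due to Charikar, Makarychev and Makarychev \cite{CMM}. Their relevance to orderings with boundedly many values was observed in \cite{GMR}. We need bounded degree and Cayley graph versions of these examples.

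We do not know how general the phenomenon is.

\begin{ques}
Is cost discontinuous on the weak equivalence classes of free actions of every finitely generated group without fixed price?
\end{ques}

\section{Preliminaries}

\subsection{Cost and weak containment}

Fix a finite generating set $S$ of $\Gamma$. Let $\cost_L(a)$ be the infimum of the costs of the finite graphings $\Psi$ of the groupoid of $a$ such that every element of $\Psi$ is piecewise an $S$-word of length at most $L$, and every element of $S$ is piecewise a $\Psi$-word of length at most $L$. By \cite[Sections 3 and 4]{CGS},
\begin{equation}\label{eq:cost}
\cost(a)=\inf_L\cost_L(a),\qquad \cost(a_\ul)=\inf_L\lim_\ul\cost_L(a_n),
\end{equation}
and the action on a finite coset space $\Gamma/\Lambda$ has cost $1+(\rank(\Lambda)-1)/[\Gamma:\Lambda]$.

Let $\St_q(a)$ be the closure of the set of arrays $(\mu(A_l\cap\gamma A_m))_{l,m\leq q,\,|\gamma|\leq q}$, where $(A_1,\dots,A_q)$ is a measurable partition. We use the sup norm on arrays. The action $a$ is \defin{weakly contained} in $b$ if $\St_q(a)\subset\St_q(b)$ for all $q$. This holds when $a$ is a factor of $b$, and it implies $\cost(a)\geq\cost(b)$ \cite[Section 3.4]{CGS}. The set $\St_q(a_\ul)$ is the Hausdorff limit of $\St_q(a_n)$ along $\ul$. We say that $a_n$ converges \defin{locally-globally} to $a$ if $\St_q(a_n)\to\St_q(a)$ for all $q$.

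\subsection{The octahedral group}

The reflection group of the regular ideal octahedron of $\mathbb H^3$ is
\[W=\langle w_1,\dots,w_4,b_1,\dots,b_4\mid w_i^2=b_i^2=1,\ [b_i,w_j]=1\text{ for }i\neq j\rangle .\]
The \defin{white} generators $w_i$ are the reflections in $\mathrm{Re}\,z=0$, $\mathrm{Re}\,z=1$, $|z-\frac12|=\frac12$ and $|z-\frac12-\ii|=\frac12$. The \defin{black} generators $b_i$, suitably numbered, are their conjugates by $z\mapsto\ii\bar z$. The subgroups $W_\circ=\langle w_i\rangle$ and $W_\bullet=\langle b_i\rangle$ are free products of four groups of order $2$. Killing the $w_i$ retracts $W$ onto $W_\bullet$, so every $W_\bullet$-set is a $W$-set.

Each generator has the form $z\mapsto g(\bar z)$ with $g\in\SL_2(\Z[\ii])$. Hence the orientation preserving subgroup $W^+$ is a finite index subgroup of $\PSL_2(\Z[\ii])$. Let $W_j$ be the kernel in $W^+$ of reduction modulo $(2+\ii)^j$, and put $X_j=W/W_j$.

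A \defin{$W$-space} is a standard (possibly finite) probability space $(X,\mu)$ with a p.m.p.\ action of $W$ in which finite subgroups act freely. For $A\subset X$ put $\partial A=\sum_i\mu(A\setminus w_iA)$. We call $X$ \defin{$h$-expanding} if $\partial A\geq h\mu(A)(1-\mu(A))$ for all measurable $A$. Let $\lambda(X)\leq\infty$ be the least size of an orbit of one of the infinite dihedral groups $\langle w_i,w_{i'}\rangle$, $i\neq i'$.

\begin{lemm}\label{lem:spaces}
\begin{enumerate}
\item There is $h>0$ such that $X_j$ is an $h$-expanding $W$-space for all large $j$. Moreover $\lambda(X_j)\to\infty$.
\item For every lattice $\Gamma<\PSL_2(\C)$, the action of $W$ on $\mathrm{Isom}(\mathbb H^3)/\Gamma$ is essentially free, and $h$-expanding for some $h>0$.
\end{enumerate}
\end{lemm}
\begin{proof}
The group $W_\circ$ contains $z+2$ and $z/(2z+1)$, hence the level $2$ congruence subgroup $\Delta$ of $\PSL_2(\Z)$. Each space has two $W^+$-invariant halves. They are exchanged by $w_1$, and also by complex conjugation, which commutes with $\Delta$. So expansion follows from a spectral gap for $\Delta$ on one half.

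In (1) this half is $\PSL_2(\Z/5^j)$, and the gap is uniform by Selberg's theorem \cite[Section 4.4]{Lub}. The stabilizers in $X_j$ are $W_j$ and $w_1W_jw_1$, which decrease to $\{1\}$. This gives the other assertions, since $W$ has finitely many conjugacy classes of torsion elements.

In (2), some tensor power of $L^2_0(\PSL_2(\C)/\Gamma)$ embeds in a multiple of the regular representation (see \cite{Sha}). So the discrete non amenable group $\Delta$ has a spectral gap. The action is essentially free because non trivial isometries have null centralizers.
\end{proof}

\subsection{Complexes and their homology}

For a $W$-space $X$, let $K(X)$ be the square complex with vertex set $X$, an edge $\{x,sx\}$ for each generator $s$, and a square for each orbit of each group $\langle b_i,w_j\rangle$, $i\neq j$. A \defin{complex over $K(X)$} is a Borel square complex $\Omega$ with a Borel map $p\colon\Omega\to K(X)$ that is an isomorphism on each cell and has fibres of bounded size. The measure $\mu$ induces a measure on the cells of $\Omega$, which we call \defin{mass}. For a finite $X$ with uniform measure, each cell has mass $1/|X|$.

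Pulling $\Omega$ back to the universal covers of the components of $K(X)$ gives a complex with a free action of the groupoid $W\ltimes X$, as in \cite{Gab02,CGS}. We write $H_*(\Omega)$ for its homology with coefficients in the algebra $\mathcal U$ of operators affiliated to $L^\infty(X)\rtimes W$.

We use the following standard facts; see \cite[Chapters 6 and 8]{Luck} and \cite{Gab02}. Finitely generated projective $\mathcal U$-modules are stable under kernels, images and cokernels, and the von Neumann dimension is additive and faithful on them. Extension of scalars to a larger von Neumann algebra is exact and preserves dimension. The module of $i$-chains has dimension equal to the mass of the $i$-cells. Finally $H_0(\Omega)=0$ when the pull-backs have only infinite components.

Let $B=B(X)$ be the $4$-regular graph of white edges, coloured by $1,\dots,4$. For a graph $Y$ over $B$, let $Y^i$ be $Y$ without its edges of colour $i$. Counting masses gives $\dim H_1(B)=1$, $\dim H_1(B^i)=\frac12$, and
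\begin{equation}\label{eq:indep}
H_1(B^i)\cap H_1(B^j)=H_1(B^i\cap B^j)=0\qquad(i\neq j).
\end{equation}

\section{$\ell^2$-Betti numbers of white graphs}

For a graph $Y$ over $B$, let $\nabla(Y)$ be the dimension of the image of $H_1(Y)$ in $H_1(B)$. The \defin{defect} of $Y$ is
\[\delta(Y)=2\nabla(Y)-\sum_{i=1}^4\nabla(Y^i).\]
It is non negative by \eqref{eq:indep}. These quantities involve only the action of $W_\circ$. This section proves the following dichotomy.

\begin{prop}\label{prop:dichotomy}
For all $h,\eps>0$ there is $\eta>0$ such that, if $X$ is $h$-expanding and $\delta(Y)<\eta$, then $\nabla(Y)<\eps$ or $\nabla(Y)>1-\eps$.
\end{prop}

\subsection{The finite case}

\begin{theo}[Jaikin-Zapirain {\cite[Theorem 1.1 and its corollaries]{JZ}}]\label{th:JZ}
Every finitely generated subgroup $A$ of a free group $F$ lies in a finitely generated subgroup $\tilde A$, its $L^2$-closure, such that $H_1(\tilde A;\mathcal U(F))\to H_1(F;\mathcal U(F))$ is injective and has the same image as $H_1(A;\mathcal U(F))$.
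\end{theo}

\begin{lemm}\label{lem:finite}
Let $X$ be a finite $W_\circ$-set, with uniform measure, on which the $w_i$ have no fixed point. For every graph $Y$ over $B$ there is $A\subset X$ with $\partial A\leq8\delta(Y)$ and $|\nabla(Y)-\mu(A)|\leq17\delta(Y)$.
\end{lemm}
\begin{proof}
We may assume that $B$ is connected. Write $\delta=\delta(Y)$.

Form $\hat B$ by attaching to a base point of $B$ one loop for each component of $Y$. Form a connected graph $\hat Y$ over $\hat B$ by joining a new base point to each component, along a path that runs once around the corresponding loop and then stays above $B$. Each new loop is covered exactly once, so a cycle of $\hat Y$ whose image is carried by $B$ is a cycle of $Y$.

Lift $\hat Y$ to the cover of $\hat B$ defined by the $L^2$-closure of the image of $\pi_1\hat Y$. Let $Y_*$ be the core of the preimage of $B$ in this cover. It is a finite graph immersed in $B$, with degrees in $\{2,3,4\}$. By Theorem~\ref{th:JZ}, $H_1(Y_*)$ injects into $H_1(B)$, with the same image as $H_1(Y)$. Also $H_1(Y^i)\to H_1(B)$ factors through $H_1(Y_*^i)$.

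Let $n_d$ be the mass of the vertices of degree $d$ in $Y_*$, so that $\nabla(Y)=n_4+n_3/2$. Likewise $\dim H_1(Y^i_*)$ is half the mass of the trivalent vertices of the core of $Y_*^i$. A vertex of degree $3$ is trivalent in only one $Y_*^i$. Let $n_4'$ be the mass of the vertices of degree $4$ having a neighbour of degree $2$. Such a vertex is not trivalent in the core of $Y^i_*$, where $i$ is the colour of the other edge at that neighbour. Therefore
\[\delta\geq 2n_4+n_3-\tfrac12(4n_4-n_4'+n_3)=\tfrac12(n_3+n_4').\]

Let $P$ be the set of vertices of degree $4$. The edges leaving $P$ have mass at most $3n_3+4n_4'\leq8\delta$. Let $\phi(x)$ count the points of $P$ above $x$. Above an edge $\{x,x'\}$ of $B$, at least $|\phi(x)-\phi(x')|$ edges leave $P$. So $A=\{\phi\geq1\}$ and $A_2=\{\phi\geq2\}$ satisfy $\partial A,\partial A_2\leq8\delta$.

Let $P_2$ be the part of $P$ above $A_2$, and $m$ its mass. At most one edge joins $P_2$ to $P\setminus P_2$ above each edge leaving $A_2$. So the edges leaving $P_2$ have mass at most $16\delta$, and the graph spanned by $P_2$ has $\dim H_1\geq m-8\delta$. Its homology injects into that of the subgraph of $B$ spanned by $A_2$, which has dimension at most $\mu(A_2)\leq m/2$. Hence $m\leq16\delta$. We conclude because $0\leq n_4-\mu(A)\leq m$ and $0\leq\nabla(Y)-n_4\leq\delta$.
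\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
Assume $\delta(Y)<\eta<1/16$. It suffices to find $A\subset X$ such that $\partial A$ and $|\nabla(Y)-\mu(A)|$ are bounded by a function of $\eta$ tending to $0$ with $\eta$.

\emph{Finite models.} Number the vertices of $Y$ above each point. Let $\alpha(x)$ record the number of vertices above $x$ and, for each $i$, the matrix counting the edges of colour $i$ from them to the vertices above $w_ix$. This finite colouring determines $Y$. Let $\alpha_R(x)=(\alpha(wx))_{w\in W_\circ,|w|\leq R}$ be its $R$-pattern at $x$.

The laws of the pairs $(\alpha_R(x),\alpha_R(w_ix))$ are four symmetric matrices with a common marginal. Approximate them within $1/R$ in total variation by rational laws with these properties and the same supports. Clearing denominators gives a finite set $X'$, with a colouring $\alpha'$ and four involutions without fixed points, that realizes the rational laws. The entry of $\alpha'$ at $w=1$ defines a graph $Y'$ over $B(X')$. Since the supports agree, $\alpha'$ is the $R$-pattern of this entry.

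The number $\nabla(Y)$ is the dimension of the space of cycles minus that of the space of cycles killed by $p$. View chains as antisymmetric functions on oriented edges. Both spaces are then kernels of self-adjoint matrices whose entries are integer combinations of elements $1_{\{\alpha_{R_0}=\mathrm{const}\}}w$, for a fixed $R_0$. The same formulas compute $\nabla(Y')$. The traces of the powers of these matrices depend only on the laws of the patterns, so they converge as $R\to\infty$.

The groupoids $W_\circ\ltimes X'$ are sofic. For integral self-adjoint matrices over sofic groupoids, convergence of these traces implies convergence of the dimensions of the kernels \cite[Section 5.2]{CGS}. Thus $\nabla(Y')\to\nabla(Y)$, and likewise $\delta(Y')\to\delta(Y)$, for any choice of the models $X'$.

\emph{Randomization.} Put $b=8\eta$ and let $H$ be the binary entropy function. We claim that $X'$ can be chosen so that every $A'\subset X'$ with $\partial A'\leq b$ is within $7H(b)$ of a union of colour classes. Replace $X'$ by many disjoint copies, with $n$ points in all, and conjugate the $w_i$ by independent uniform colour preserving permutations. This does not change the laws of the pairs.

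Call $\varphi=\mathbb E[1_{A'}\mid\alpha']$ the profile of $A'$, and put $\mathcal H(\varphi)=\int H(\varphi)$. There are polynomially many profiles, and $e^{n\mathcal H(\varphi)+o(n)}$ sets of profile $\varphi$. At most $e^{n\mathcal H(\varphi)/2}$ of them are $w_i$-invariant. Indeed, give any set $E$ the weight $\prod_{x\in E}\varphi(x)^{1/2}\prod_{x\notin E}(1-\varphi(x))^{1/2}$. Sets of profile $\varphi$ have weight $e^{-n\mathcal H(\varphi)/2}$, and the $w_i$-invariant sets have total weight at most $1$, by Cauchy--Schwarz on each edge.

If $\mu(A'\setminus w_iA')\leq b$, then the profile of the invariant set $A'\cap w_iA'$ has entropy at most $\mathcal H(\varphi)+H(b)$, and $A'$ is obtained from that set by adding at most $bn$ points. So there are at most $e^{n(\mathcal H(\varphi)+3H(b))/2+o(n)}$ such sets of profile $\varphi$. By independence, the expected number of sets of profile $\varphi$ with $\partial A'\leq b$ is at most
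\[e^{n\mathcal H(\varphi)}\bigl(e^{n(3H(b)-\mathcal H(\varphi))/2}\bigr)^4e^{o(n)}=e^{n(6H(b)-\mathcal H(\varphi))+o(n)}.\]
So for some outcome, $\partial A'\leq b$ implies $\mathcal H(\varphi)\leq7H(b)$. Since $\min(\varphi,1-\varphi)\leq H(\varphi)$, the claim follows.

For large $R$ we have $\delta(Y')<\eta$. Apply Lemma~\ref{lem:finite} to $Y'$, approximate the resulting set by a union of colour classes, and let $A$ be the corresponding subset of $X$. As $R\to\infty$,
\[\partial A\leq b+28H(b)+o(1),\qquad|\nabla(Y)-\mu(A)|\leq17\eta+7H(b)+o(1).\qedhere\]
\end{proof}

\section{Graphings, cost and feedback arc sets}\label{sec:circuits}

Let $k,N\geq4$ be even. We regard a finite set $V$ with an action of the free group $\FF_k=\langle t_1,\dots,t_k\rangle$ as a digraph with the $k|V|$ arcs $v\to t_iv$.

The \defin{circuit} $D_V$ has vertex set $V\times\{1,\dots,2N\}\times\Z/(k/2)$. The second coordinate is the \defin{layer}. Two oriented edges go from $(v,l,m)$ to $(v,l+1,m)$ and $(v,l+1,m+1)$. Their colours are $1$ and $2$ if $l$ is even, and $3$ and $4$ if $l$ is odd. When $l=2N$ we read $l+1$ as $1$, number these $k$ edges independently of $v$, and replace $v$ by $t_iv$ in the head of the $i$-th one.

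Every vertex meets one edge of each colour. So $D_V$ is a $W_\bullet$-set, and hence a $W$-set. We study the diagonal action on $D_V\times X$, for a $W$-space $X$.

\begin{prop}\label{prop:upper}
We have $\cost(D_V\times X)\leq1+k\,\fas(V)+2/\lambda(X)$.
\end{prop}
\begin{proof}
Let $f$ realize $\fas(V)$, and let $V_0$ be the set of heads of the arcs along which $f$ does not increase. We select three kinds of edges of $K(D_V\times X)$.
\begin{itemize}
\item Above each $d\in D_V$, the white edges of the two outgoing colours of $d$.
\item Above each $d$ lying over $V_0$, the other white edges as well.
\item Above each edge entering $d$, the black edges ending in a complete section for the dihedral group given by the two outgoing colours of $d$.
\end{itemize}
The first kind costs $1$ and the second at most $k\,\fas(V)$. The third can be made to cost less than $2/\lambda(X)+\eps$, for any $\eps>0$.

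Suppose that the edges entering $d$ have colours $i$ and $j$, and that all white edges above their tails are generated. The squares propagate the selected black edges along the dihedral orbits, which gives all black edges above these two edges. As $w_j$ commutes with $b_i$, and $w_i$ with $b_j$, we then get all white edges above $d$. By induction on $f$ and on the layer, all white edges are generated. The same propagation then gives all black edges.
\end{proof}

\begin{theo}\label{th:lower}
For every $k$ and every $h>0$ there are $N$, a constant $c>0$ and integers $q(L)$ with the following property. If $X$ is an $h$-expanding $W$-space whose atoms have measure at most $1/(20k^2)$, then for all $V$ and $L$,
\[\cost_L(D_V\times X)\geq1+c\,\fas_{q(L)}(V).\]
In particular $\cost(D_V\times X)\geq1+c\,\fas(V)$.
\end{theo}

In the rest of this section $D=D_V$, $K=K(D\times X)$ and $\eps=1/(10k)$. We multiply all masses and dimensions over $K$ by $2|D|$, so that $\{d\}\times X$ has mass $2$.

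\subsection{Graphs of spaces}

A complex $\Omega$ over $K$ is a graph of spaces over $D$. The vertex space $\Omega_d$ is the white graph above $\{d\}\times X$, a graph over $K_d=B(X)$. The edge space $\Omega_e$ has a vertex for each black edge above $e$, and an edge for each square above $e$. If $e$ has colour $i$ and $d$ is one of its ends, then $\Omega_e$ maps to $\Omega_d^i$, and $K_e$ maps isomorphically onto $K_d^i$. We have the natural exact sequence
\begin{equation}\label{eq:MV}
\bigoplus_eH_1(\Omega_e)\xrightarrow{\ \partial\ }\bigoplus_dH_1(\Omega_d)\longrightarrow H_1(\Omega).
\end{equation}

Let $x_d\in[0,2]$ be the dimension of the image of $H_1(\Omega_d)$ in $H_1(K_d)$. Let $E_e$ be the image of $H_1(\Omega_e)$ in $H_1(K_e)$, and $y_e=\dim E_e\in[0,1]$. By \eqref{eq:indep},
\begin{equation}\label{eq:pair}
y_e+y_{e'}\leq x_d\qquad\text{for distinct edges }e,e'\text{ at }d.
\end{equation}

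For $v\in V$, the first $N$ layers over $v$ form the \defin{cylinder} $v^-$, and the last $N$ form the cylinder $v^+$. Adjacent cylinders have opposite signs. A cylinder $C$ has $2k$ outer edges and at most $k+1$ neighbours. Its inner edges fall into $N-1$ \defin{sections}, each made of the $k$ edges between two consecutive layers. The \defin{weight} of a section is the sum of its $y_e$. Put
\[\Phi_C=\sum_{d\in C}x_d-\sum_{e\text{ inner}}y_e .\]

\begin{lemm}\label{lem:thin}
Let $N$ be large enough in terms of $k$ and $h$. If $\Phi_C<k-\eps$, then $C$ has a section of weight at most $\eps$.
\end{lemm}
\begin{proof}
The number $\delta_d=2x_d-\sum_{e\ni d}y_e$ is at least twice the defect of $\Omega_d$ as a graph over $B(X)$. By Proposition~\ref{prop:dichotomy}, if $\delta_d$ is small then $x_d$ is close to $0$ or to $2$. So there is $\eta>0$ such that, when $\delta_d<\eta$, the four $y_e$ at $d$ are either all at most $\eps/k$ or all at least $1-\eps/k$. Take $N\geq4k/\eta$.

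We have $\sum_{d\in C}\delta_d\leq2\Phi_C<2k$. Hence $\delta_d<\eta$ throughout some two consecutive layers. These span a connected graph, so the section between them has weight at most $\eps$ or at least $k-\eps$.

Now sum \eqref{eq:pair} over $d\in C$, using at each $d$ the two edges on the side facing this section. Its edges are counted twice and the other inner edges once. So its weight is at most $\Phi_C$, which excludes the second case.
\end{proof}

\subsection{Folding a graphing}

Fix a graphing $\Psi$ as in the definition of $\cost_L(D\times X)$, and put $r=2|D|(\cost(\Psi)-1)$.

\begin{lemm}\label{lem:fold}
There are maps $\Omega(0)\to\dots\to\Omega(T)$ of complexes over $K$, with $T$ depending only on $k$ and $L$, such that:
\begin{enumerate}
\item $\Omega(0)$ is a graph with $\dim H_1(\Omega(0))\leq r$, and each map is onto on $H_1$;
\item each $y_e$ increases by at most $\eps/k$ at each step;
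\item in $\Omega(T)$ we have $x_d=2$ for all $d$.
\end{enumerate}
\end{lemm}
\begin{proof}
Start from the vertex set $D\times X$. For each arrow of $\Psi$ that is not a unit, attach a path of length at most $L$ spelling it. This is $\Omega(0)$. Since $\Psi$ generates, its pull-backs are connected and infinite, so $\dim H_1(\Omega(0))\leq r$.

For each $(d,x,i)$ choose measurably a path of length at most $L^2$ in $\Omega(0)$, from $(d,x)$ to $(d,w_ix)$, whose label equals $w_i$ in $W$. By Tits' solution of the word problem, the label reduces to $w_i$ by commutations and cancellations $ss\to1$, in a number of moves bounded in terms of $L$. We realize these moves on the complex, updating the path each time.

For a commutation, attach a square along the two edges concerned, with one new vertex and two new edges. This is a homotopy equivalence, and it adds a pendant edge to one edge space.

For a cancellation, identify the two edges concerned and their outer ends. This is onto on $H_1$: the kernel of the chain map has no $H_0$, because a difference of identified vertices bounds a difference of identified edges. A white fold changes no edge space. A black fold identifies two vertices of one edge space.

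So $y_e$ increases by at most the mass of the black folds performed above $e$. Partition $X$ into boundedly many sets of measure at most $1/(20k^2)$. Partition $D$ into a number of sets bounded in terms of $L$, each having its points more than $2L^2$ apart. One step consists in choosing $i$, a piece of $X$ and a piece of $D$, and performing one move on each of the corresponding paths. The paths of this step that pass above a given $e$ have mass at most $2/(20k^2)=\eps/k$. This gives (2).

After a bounded number of steps every path is a single edge. Then $\Omega_d\to K_d$ has a right inverse, which gives (3).
\end{proof}

\subsection{From the folding sequence to an ordering}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
At time $T$ we have $\Phi_C\geq Nk-(N-1)k=k$. Let $\tau(C)$ be the first time at which $\Phi_C\geq k-\eps$. Then
\begin{equation}\label{eq:thin}
\text{at every time }t\leq\tau(C),\ C\text{ has a section of weight at most }2\eps .
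\end{equation}
For $t=0$ all weights vanish. Otherwise apply Lemma~\ref{lem:thin} at time $t-1$, and then Lemma~\ref{lem:fold}(2).

Call $C$ \defin{deficient} if fewer than $k$ of its outer edges lead to cylinders with strictly smaller $\tau$. We claim that there are at most $4r$ deficient cylinders.

For $U\subset D$, let $\beta(t,U)$ be the codimension in $H_1(\Omega(t))$ of the image of $\bigoplus_{d\in U}H_1(\Omega(t)_d)$. It lies in $[0,r]$ and is non increasing in $t$ and in $U$. List the deficient cylinders of a given sign in order of non decreasing $\tau$. Let $C$ be one of them, $t=\tau(C)$, and $U$ the union of the preceding ones. The claim follows by summation once we prove
\begin{equation}\label{eq:drop}
\beta(t,U)-\beta(t,U\cup C)\geq\tfrac12 .
\end{equation}

We work in $\Omega=\Omega(t)$. Let $M=\bigoplus_{d\in C}H_1(\Omega_d)$, and let $M_0\subset M$ consist of the elements whose image in $H_1(\Omega)$ comes from $U$. The left side of \eqref{eq:drop} is
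\[\dim M/M_0\geq\dim p_*M-\dim p_*M_0=\sum_{d\in C}x_d-\dim p_*M_0 .\]
Let $\Xi$ be the module of those $\xi\in\bigoplus_eE_e$ such that $\partial\xi$ vanishes outside $U\cup C$. By \eqref{eq:MV}, every element of $p_*M_0$ is the restriction to $C$ of $\partial\xi$ for some $\xi\in\Xi$. So $\dim p_*M_0$ is at most the dimension of the projection of $\Xi$ to the edges meeting $C$.

The inner edges contribute at most $\sum_{e\text{ inner}}y_e$ to this dimension. The edges to cylinders with smaller $\tau$ contribute at most $k-1$. Let $C'$ be any other neighbour of $C$. It has the opposite sign, so $\partial\xi$ vanishes on it. By \eqref{eq:indep}, if $\xi$ vanishes on two edges at a vertex of $C'$, it vanishes on all four. Hence the values of $\xi$ on the edges meeting $C'$ are determined by its values on any one section of $C'$. By \eqref{eq:thin}, the edges to $C'$ contribute at most $2\eps$. Altogether
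\[\dim M/M_0\geq\Phi_C-(k-1)-2(k+1)\eps\geq1-(2k+3)\eps\geq\tfrac12 .\]
This proves the claim.

Let $m^-(C)$ and $m^+(C)$ count the outer edges of $C$ leading to strictly smaller and to strictly larger $\tau$. Call $C$ \defin{balanced} if both equal $k$. The numbers $m^--m^+$ add up to $0$. They are at least $-2k$ on deficient cylinders, and at least $1$ on the other unbalanced ones. So at most $4(2k+1)r$ cylinders are unbalanced.

Suppose that $v^-$ and $v^+$ are both balanced. They are joined by $k$ edges, so one of the following holds simultaneously for all arcs $u\to v\to u'$:
\[\tau(u^+)<\tau(v^-)<\tau(v^+)<\tau(u'^-),\quad\text{or}\quad\tau(u^+)>\tau(v^-)>\tau(v^+)>\tau(u'^-).\]
Put $f(v)=\tau(v^-)$ in the first case and $f(v)=-\tau(v^-)$ in the second. Put $f=0$ at all other vertices. If an arc joins two vertices with balanced cylinders, both are in the same case and $f$ increases along it.

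Thus $f$ takes at most $q(L)=2T+1$ values, and fails to increase along at most $8k(2k+1)r$ arcs. Since $|D|=Nk|V|$, we get
\[\fas_{q(L)}(V)\leq16Nk(2k+1)(\cost(\Psi)-1).\]
Take the infimum over $\Psi$. The last assertion of the theorem follows from \eqref{eq:cost}.
\end{proof}

\section{Almost acyclic and almost reversible digraphs}\label{sec:digraphs}

Fix once and for all an even $k\geq4$ such that each of the groups $H_n=\SL_3(\Z/2^n)$, and $\Sym(m)$ for large $m$, has a generating tuple $(s_1=1,s_2,\dots,s_k)$ with
\[\Bigl\|\frac1k\sum_is_i\Bigr\|_{\ell^2_0}\leq\frac1{128}.\]
For the $H_n$ we use the reductions of a single tuple of $\SL_3(\Z)$. Such tuples exist by property (T) and by Kassabov's theorem that symmetric groups have expanding generating sets of bounded size \cite{Kas}: take all words of a large fixed length in symmetric generating tuples, padded with $1$'s to a common even size.

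A \defin{model} is a finite set $V=Z\times H$, where $H$ is one of these groups acting by left multiplication, together with a permutation $\pi$ of $V$. It is an $\FF_k$-set through $t_i=s_i\pi$. Its components are the orbits of $\langle H,\pi\rangle$. Let $M(z,z')$ be the proportion of $\{z\}\times H$ that $\pi$ sends into $\{z'\}\times H$. This matrix is doubly stochastic.

Regard a map $\theta\colon Z\to\{1,\dots,q\}$ as a function on $V$, and let $P_\theta$ be the law of $(\theta(x),\theta(\pi x))$. We define the \defin{asymmetries}
\[\as_q(V)=\max_\theta\sum_{l,m}|P_\theta(l,m)-P_\theta(m,l)|,\qquad\as(V)=\max_q\as_q(V).\]
By Cauchy--Schwarz, $\as_q(V)\leq q\|M-M^{T}\|$. Changing $\pi$ on a proportion $\eps$ of the points changes $\as_q$ by at most $4\eps$.

\begin{lemm}\label{lem:as}
If $\as_q(V)<1$, then $\fas_q(V)\geq1/128$.
\end{lemm}
\begin{proof}
Suppose that $f\colon V\to\{1,\dots,q\}$ fails to increase along a proportion less than $1/128$ of the arcs. Put $g=f\circ\pi^{-1}$. Let $\theta(z)$ be the largest value such that $A_z=\{g\geq\theta(z)\}$ has density at least $1/8$ in $\{z\}\times H$. Let $\rho_z$ be the density there of $A'_z=\{f\leq\theta(z)\}$.

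If $y\in A_z$ and $s_iy\in A'_z$, then $f$ does not increase along $\pi^{-1}y\to s_iy$. By the spectral bound, such pairs $(y,i)$ have density at least $\rho_z/8-1/128$ above $z$. So the average of $\rho_z$ is less than $1/8$. The set $\{g>\theta\}$ also has density less than $1/8$. Hence more than $3/4$ of the points satisfy
\[\theta(x)<f(x)=g(\pi x)\leq\theta(\pi x),\]
which gives $\as_q(V)>1$.
\end{proof}

\subsection{Covers}

A model is \defin{linear} if $H=H_n$ for some $n$. A \defin{cover} of it is a model $V'=(Z\times Y)\times H_{n'}$, $n'\geq n$, such that the projection to $V$ intertwines the two permutations. Choosing a bijection $H_{n'}=H_n\times Q$ over $H_n$, we write $V'=V\times Y\times Q$. The cover $V\times Q$ with permutation $\pi\times\mathrm{id}$ is called a \defin{lift} of $V$. A lift has the same matrix $M$, hence the same asymmetries and number of components.

Let $h_J=\sum_{l\leq J}1/l$, and let $\nu_J(l)=1/(lh_J)$ for $1\leq l\leq J$. This probability measure moves only forward. Yet, by the classical bound $|\sum_{l\leq J}\sin(lt)/l|\leq2$, its Fourier transform satisfies
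\begin{equation}\label{eq:sine}
|\mathrm{Im}\,\hat\nu_J|\leq2/h_J .
\end{equation}

Given a linear model $V$, choose $Q$ and a map $d\colon Q\to\{1,\dots,J\}$ that takes the value $1$ and whose law is within $1/h_J$ of $\nu_J$ in $\ell^1$. For every $m$, let $V[J,m]$ be the cover $V\times\Z/m\times Q$ with permutation
\[(v,u,\omega)\mapsto(\pi v,u+d(\omega),\omega).\]

\begin{lemm}\label{lem:hilbert}
We have $\fas(V[J,m])\leq J/m$ and $\as_q(V[J,m])\leq\as(V)+6q/h_J$.
\end{lemm}
\begin{proof}
For the first bound, order by $u\in\{0,\dots,m-1\}$. The matrix of the cover is $M\otimes A$, where $A$ is convolution by the law of $d$. By \eqref{eq:sine}, $\|A-A^T\|\leq6/h_J$. Now write
\[M\otimes A-M^T\otimes A^T=(M-M^T)\otimes A+M^T\otimes(A-A^T),\]
and estimate the first term in $\ell^1$ and the second in operator norm.
\end{proof}

The next lemma reproduces a colouring of a cover with small $\as_{q'}$ on a cover with small $\as$.

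\begin{lemm}\label{lem:transfer}
Given a linear model $V$, integers $q,R$ and $\eps>0$, there is $q'$ with the following property. Let $V'$ be a cover of $V$, with a colouring $\alpha$ by $q$ colours. After replacing $V'$ by a lift, one can change its permutation $\pi'$ into a permutation $\pi''$, defining a cover $V''$ of $V$, so that:
\begin{enumerate}
\item $\as(V'')\leq\as_{q'}(V')+\eps$;
\item for each $g\in\FF_k$ of length at most $R$, the colour $\alpha(gx)$ is the same in $V'$ and in $V''$ for all but a proportion $\eps$ of the points $x$.
\end{enumerate}
\end{lemm}
\begin{proof}
It suffices to obtain (1) together with $\alpha(\pi''x)=\alpha(\pi'x)$ for most $x$. Indeed, apply this weaker statement, with a smaller $\eps$, to the colouring $\hat\alpha(x)=(\alpha(gx))_g$, where $g$ runs over the words of length at most $2R+1$ in $\pi'$, the $s_i$ and their inverses. For each letter $u$, now acting in $V''$, the entry $g$ of $\hat\alpha(ux)$ equals the entry $gu$ of $\hat\alpha(x)$ for most $x$. Then (2) follows by induction on the length.

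Write $V'=V\times Y\times Q$. Consider the laws of $\alpha$ and of $\alpha\circ\pi'$ on the sets $\{(v,y)\}\times Q$. Partition $Y$ into classes on each of which these laws vary by at most $\eps$ in total variation, for every $v$. The number of classes is bounded by some $q_0(|V|,q,\eps)$, and we put $q'=|Z|q_0$. Lifting does not change these laws, so we may assume $|Q|\geq q|Y|/\eps$.

Fix $v$. For $x$ uniform above $v$, let $P_v(y,y',l)$ be the joint law of the $Y$-coordinates of $x$ and $\pi'x$ and of the colour $\alpha(\pi'x)$. Let $\bar P_v$ be its average over the class of $y$ and the class of $y'$. The $(y,l)$ and $(y',l)$ marginals of $\bar P_v$ are within $\eps$ of those of $P_v$. Remove a mass at most $2\eps$ from $\bar P_v$ so that both marginals are dominated by those of $P_v$. Then round down to multiples of $1/(|Y||Q|)$, losing at most $\eps$ more.

The resulting array is realized by a partial bijection $\pi''$ from the fibre of $v$ to the fibre of $\pi v$, with $\alpha(\pi''x)=\alpha(\pi'x)$. Complete it arbitrarily on the remaining proportion, at most $3\eps$.

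The law on $(Z\times Y)^2$ defined by $\pi''$ is within $3\eps$, in total variation, of the average over classes of the law defined by $\pi'$. The asymmetry of this average is at most $\as_{q'}(V')$. So $\as(V'')\leq\as_{q'}(V')+12\eps$, and we rescale $\eps$.
\end{proof}

\subsection{Cayley digraphs}

\begin{lemm}\label{lem:cayley}
For every $\eps>0$ there is a model $V$ which is a finite group, with the $t_i$ acting by left multiplication, such that $\fas(V)<\eps$ and $\|M-M^T\|<\eps$.
\end{lemm}
\begin{proof}
We may assume $\eps<1$. Choose a rational $0<\beta<\eps/2$, then $J$ with $4/(\beta h_J)<\eps$, then $n>2J/\eps$. Let $\nu=(1-\beta)\nu_J+\beta\,\mathrm{Unif}$ on $\Z/n$. For arbitrarily large $m$ there is $d\in Z=(\Z/n)^m$ whose coordinates have empirical law $\nu$ and sum $0$.

Let $V=Z\rtimes\Sym(m)$, and let $\pi$ be left multiplication by $d$. Write the elements of $V$ as $\sigma z$. Since $d\sigma z=\sigma(\sigma^{-1}d\sigma)z$, the matrix $M$ is convolution on $Z$ by a uniformly permuted copy of $d$. Ordering by $z_1\in\{0,\dots,n-1\}$ gives $\fas(V)\leq\beta+J/n<\eps$.

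Let $\omega$ be a primitive $n$-th root of unity. The eigenvalues of $M$ are
\[\Lambda(\xi)=\mathbb E_\sigma\,\omega^{\sum_i\xi_id_{\sigma(i)}},\qquad\xi\in Z .\]
We must show that $2|\mathrm{Im}\,\Lambda(\xi)|<\eps$. Adding a constant to $\xi$ does not change $\Lambda(\xi)$, so we may assume that $0$ is a most frequent coordinate of $\xi$. Let $l$ be the number of non zero coordinates.

For independent $u,u'$ of law $\nu$, put $\kappa=\max_{t\neq0}\mathbb E|1+\omega^{t(u-u')}|/2$. Since $\nu$ has full support, $\kappa<1$. Fix $l_0$ with $2\kappa^{l_0}<\eps$. As $m\to\infty$, any $2l_0$ of the variables $d_{\sigma(i)}$ become independent, so the errors below are uniform in $\xi$.

If $l\leq l_0$, then $\Lambda(\xi)=\prod_{\xi_i\neq0}\hat\nu(\xi_i)+o(1)$. Each factor has modulus at most $1-\beta$, and imaginary part at most $2/h_J$ in absolute value. So the imaginary part of the product is bounded by $l(1-\beta)^{l-1}\cdot2/h_J\leq2/(\beta h_J)$.

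If $l>l_0$ and $m\geq nl_0$, choose $l_0$ disjoint pairs of indices $(i,i')$ with $\xi_i\neq0=\xi_{i'}$. Averaging first over the transpositions of these pairs gives $|\Lambda(\xi)|\leq\kappa^{l_0}+o(1)$.
\end{proof}

\section{Group actions and cost}

Under the hypotheses of Theorem~\ref{th:lower}, Lemma~\ref{lem:as} gives
\begin{equation}\label{eq:key}
\as_{q(L)}(V)<1\quad\Longrightarrow\quad\cost_L(D_V\times X)\geq1+c_0,\qquad c_0=c/128 .
\end{equation}

\subsection{Lattices}\label{sec:lattices}

\begin{proof}[Proof of Theorem~\ref{th:lattices}]
Let $G=\mathrm{Isom}(\mathbb H^3)$ and $X=G/\Gamma$. Choose $h$ by Lemma~\ref{lem:spaces} and $N$ by Theorem~\ref{th:lower}. Let $V$ be the model $H_1$ with $Z$ a point and $\pi=\mathrm{id}$, so that $\as(V)=0$.

For fixed $J$, the connected models $V[J,2^n]$ form a projective system of $\FF_k$-sets. Let $D_J$ be the projective limit of their circuits, and $a'_J$ the action of $W$ on $D_J\times X$. It is free. It is ergodic because $W_\circ$ is ergodic on $X$ and $W_\bullet$ is ergodic on $D_J$. By Proposition~\ref{prop:upper}, Lemma~\ref{lem:hilbert} and monotonicity under factors, $\cost(a'_J)=1$.

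Each $\St_q(a'_J)$ is the limit of the corresponding sets at the finite levels. So, if $n(J)$ grows fast enough, $a'_\ul$ is weakly equivalent to the ultraproduct of the actions on $D_{V[J,2^{n(J)}]}\times X$. For fixed $L$, Lemma~\ref{lem:hilbert} shows that \eqref{eq:key} applies to these for all large $J$. By \eqref{eq:cost}, $\cost(a'_\ul)\geq1+c_0$ for every $\ul$.

The group $W\times\Gamma$ acts essentially freely and ergodically on $D_J\times G$, with $\Gamma$ acting on the right of $G$. The quotient by $\Gamma$ is $a'_J$. Let $a_J$ be the action of $\Gamma$ on the quotient by $W$, which is free and ergodic. Gaboriau's induction formula \cite[Proposition II.6]{Gab00} gives
\begin{equation}\label{eq:induction}
\mathrm{covol}(W)\,(\cost(a_J)-1)=\mathrm{covol}(\Gamma)\,(\cost(a'_J)-1).
\end{equation}
So $\cost(a_J)=1$. It remains to check that \eqref{eq:induction} also holds for $a_\ul$ and $a'_\ul$.

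Let $\Sigma$ be the union, over compact $C\subset G$, of the ultraproducts of the spaces $D_J\times C$. It carries an action of $W\times\Gamma$. Let $F\subset G$ be a locally finite fundamental domain for either lattice. The points of $\Sigma$ represented by sequences in $D_J\times F$ form a fundamental domain for that lattice. They are conull in the ultraproduct of the spaces $D_J\times F$, because $F$ has finite measure. So the two quotient actions of $\Sigma$ are $a_\ul$ and $a'_\ul$.

Take a countably generated invariant $\sigma$-algebra on $\Sigma$ for which the limit map $\Sigma\to G$ is measurable, and which contains both fundamental domains and the sets defining graphings that approach both costs. It defines a standard factor whose quotient actions are free and have the same costs as before. The induction formula applies to this factor.
\end{proof}

\subsection{Normal subgroups}\label{sec:normal}

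From now on $h$ is given by Lemma~\ref{lem:spaces}(1), and $N$ by Theorem~\ref{th:lower}. We take $j\geq j_0$, where $j_0$ is so large that Theorem~\ref{th:lower} applies to all these $X_j$. If $V$ is connected, then $W$ is transitive on $D_V\times X_j$.

\begin{proof}[Proof of Theorem~\ref{th:normal}]
Let $D_*$ be the circuit of the one point digraph. Let $\Gamma_0$ be the stabilizer in the torsion free group $W_{j_0}$ of a vertex $d$ of $D_*$. Every $D_V$ covers $D_*$, and $\Gamma_0$ acts on the fibre $V$ above $d$ through a homomorphism $\psi\colon\Gamma_0\to\FF_k$ independent of $V$.

Apply Lemma~\ref{lem:cayley} with $\eps=1/j$, and let $V_j=\FF_k/N_j$ be a component of the resulting model. The subgroup $N_j$ is normal. All components are isomorphic, so passing to one of them does not change any $\fas_q$. Then $D_{V_j}\times X_j=W/\Gamma_j$, where $\Gamma_j=\psi^{-1}(N_j)\cap W_j$ is normal in $\Gamma_0$.

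The sequence $(\Gamma_j)_j$ is Farber because $W_j$ decreases to $\{1\}$. Its rank gradient is $0$ by Proposition~\ref{prop:upper}. By Lemma~\ref{lem:as}, $\fas_q(V_j)\geq1/128$ as soon as $j\geq q$. So, by Theorem~\ref{th:lower} and \eqref{eq:cost}, every ultraproduct of the $W$-sets $W/\Gamma_j$ has cost at least $1+c_0$. It is induced from the ultraproduct $a_\ul$ of the $\Gamma_0$-sets $\Gamma_0/\Gamma_j$. Adding a spanning tree on $W/\Gamma_0$ to a graphing of $a_\ul$, we get $\cost(a_\ul)\geq1+[W:\Gamma_0]\,c_0$.
\end{proof}

\subsection{Farber sequences with a prescribed limit}\label{sec:farber}

Put $r_j(V)=\cost(D_V\times X_j)-1\in[0,3]$. Call a linear model \defin{admissible} if it is connected and $\as(V)<1$. By \eqref{eq:key}, such a model has $r_j(V)\geq c_0$. An admissible model $V$ is \defin{$j$-minimal} if all its admissible covers $V'$ satisfy $r_j(V')>r_j(V)-1/j$. Every admissible model has a $j$-minimal cover: take an admissible cover that nearly attains the infimum of $r_j$.

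\begin{lemm}\label{lem:connect}
Let $V'$ be a cover of a connected linear model $V$, and fix $j$ and $\eps>0$. By changing the permutation of a lift of $V'$ on a proportion less than $\eps$ of the points, one can obtain a connected cover $V''$ of $V$ with $r_j(V'')\leq r_j(V')+\eps$.
\end{lemm}
\begin{proof}
In each component of a lift, choose a point above one fixed point of $V$. Precompose the permutation with a cycle through these points. This merges their cycles, and gives a connected cover of $V$. The number of modified points does not depend on the lift.

Pull back to the lift a nearly optimal graphing of the finite $W$-set $D_{V'}\times X_j$. Every edge is a product of its arrows, along a path whose length is bounded independently of the lift. After the modification, use the same words at the same starting points, and add the edges whose paths met a modified edge. This graphing generates. Only boundedly many edges were added, so the extra cost tends to $0$ as the lift grows.
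\end{proof}

\begin{lemm}\label{lem:interval}
Let $V$ be $j$-minimal, and put $\eps_j=4/j+2/\lambda(X_j)$. For all $q$, all $\kappa>\as(V)$ and all $s\in[0,r_j(V)]$, there is a connected cover $U$ of $V$ with $\as_q(U)<\kappa$ and $|r_j(U)-s|\leq\eps_j$.
\end{lemm}
\begin{proof}
Lemma~\ref{lem:hilbert}, Proposition~\ref{prop:upper} and Lemma~\ref{lem:connect} give a connected cover $U_0$ with $\as_q(U_0)<\kappa$ and $r_j(U_0)\leq\eps_j$.

Given $U_m$, form a disjoint union of copies of $U_m$ and of a lift of $V$, in proportions $1-1/j$ and $1/j$. Each of $r_j$, $\as_q$ and $\as$ is at most the weighted average of its values on the pieces. Lemma~\ref{lem:connect}, with a small enough error, gives a connected cover $U_{m+1}$ with $\as_q(U_{m+1})<\kappa$ and
\[r_j(U_{m+1})\leq r_j(U_m)+\frac4j,\qquad\as(U_{m+1})\leq\Bigl(1-\frac1j\Bigr)\as(U_m)+\frac{\as(V)}j+2^{-m}.\]
For large $m$ the model $U_m$ is admissible, so $r_j(U_m)>r_j(V)-1/j$. Take the first $U_m$ with $r_j(U_m)\geq s-1/j$.
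\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:range}]
Let $a_j(V)$ be the action of $\Gamma=\PSL_2(\Z[\ii])$ induced from the $W^+$-set $D_V\times W^+/W_j$. For connected $V$ it is transitive, and it has a point stabilizer in common with the $W$-set $D_V\times X_j$. Hence
\begin{equation}\label{eq:rank}
\cost(a_j(V))=1+\iota\,r_j(V),\qquad\iota=2/[\Gamma:W^+].
\end{equation}
Its stabilizers lie in the principal congruence subgroup of level $(2+\ii)^j$. So any sequence of these actions with $j\to\infty$ is Farber. Also, $a_j(V)$ is a skew product with fibre $V$, over a finite $\Gamma$-set and for an $\FF_k$-valued cocycle that are both independent of $V$.

Choose $(\theta_j)_j$ dense in $[0,1]$, and a $j_0$-minimal model $V_{j_0}$. Given a $j$-minimal model $V_j$, we construct two connected covers $U_j$ and $V_{j+1}$ of $V_j$ such that:
\begin{enumerate}
\item $|r_j(U_j)-\theta_jr_j(V_j)|\leq\eps_j$;
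\item for $q\leq j$, the set $\St_q(a_j(U_j))$ lies in the $2/j$-neighbourhood of $\St_q(a_j(V_{j+1}))$;
\item $V_{j+1}$ is $(j+1)$-minimal.
\end{enumerate}

For any $U$, the sets $\St_q(a_j(U))$ with $q\leq j$ have $1/j$-nets of size bounded in terms of $j$. The partitions realizing all these nets are encoded by one colouring $\alpha$ of $U$ with $q_j$ colours. Their arrays are determined by the laws of the pairs $(\alpha(x),\alpha(gx))$, $|g|\leq R_j$. Here $q_j$ and $R_j$ do not depend on $U$.

Apply Lemma~\ref{lem:transfer} to $V_j$, $q_j$, $R_j$ and a small $\eps$, which gives $q'$. Lemma~\ref{lem:interval} provides $U_j$ satisfying (1) and $\as_{q'}(U_j)<\as(V_j)+\eps$. Transfer its colouring $\alpha$ by Lemma~\ref{lem:transfer}, and make the resulting cover connected by Lemma~\ref{lem:connect}. We obtain a connected cover of $V_j$ with asymmetry at most $\as(V_j)+6\eps$. For $\eps$ small enough it is admissible and satisfies (2). Let $V_{j+1}$ be a $(j+1)$-minimal cover of it. Passing to a cover only enlarges $\St_q$, so (2) persists.

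The actions $a_j(V_j)$ form a projective system. Its limit $a$ is a free profinite action. By the theorem of Ab\'ert and Nikolov \cite{AN} and by \eqref{eq:rank},
\[\cost(a)=\lim_j\cost(a_j(V_j))=1+\iota\lim_jr_j(V_j)\geq1+\iota c_0 .\]

The sets $\St_q(a_j(V_j))$ increase and converge to $\St_q(a)$. For $j\geq q$, the set $\St_q(a_j(U_j))$ contains $\St_q(a_j(V_j))$, and by (2) it lies within $2/j$ of $\St_q(a)$. So $a_j(U_j)$ converges locally-globally to $a$. Let $\Gamma_j$ be a point stabilizer of $a_j(U_j)$. By (1) and \eqref{eq:rank},
\[\frac{\rank(\Gamma_j)-1}{[\Gamma:\Gamma_j]}=\theta_j\,(\cost(a)-1)+o(1).\]
The limit points of this sequence are exactly the points of $[0,\cost(a)-1]$. In particular $\mathscr C_*(\Gamma)=1$, by \eqref{eq:CGS}.
\end{proof}

\end{document}
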